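\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PoM}{\mathcal P^1\mathcal M}
\newcommand{\QoM}{\mathcal Q^1\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\hH}{\widehat H}
\newcommand{\hW}{\widehat W}
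\newcommand{\Ha}{H_{\mathrm{abs}}}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\kk}{\mathbf k}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Invariant measures for the earthquake flow]{Invariant measures for the earthquake flow\\ and flat surfaces with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the ergodic horocycle-invariant probability measures on moduli spaces of translation surfaces with horizontal boundary and no interior horizontal saddle connection. Each is Lebesgue measure on a compact family of translates of the linear space defining an invariant subvariety. In every genus, this determines all ergodic earthquake-invariant probability measures whose laminations have at most one component that is not a closed curve, and reduces the others to joinings. In genus two it gives a complete analogue of Ratner's measure classification for the earthquake and horocycle flows.
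\end{abstract}

\maketitle

\section{Introduction}

Thurston's earthquake flow acts on the bundle $\PoM_g$ of unit length measured laminations over moduli space. The group $P$ generated by
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix}
\quad\text{and}\quad
U=\left\{u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}\right\}
\]
acts on the bundle $\QoM_g$ of unit area quadratic differentials. Mirzakhani found a measurable conjugacy between the earthquake flow and the horocycle flow $U$ \cite{Mi}. Calderon and Farre extended it to a Borel isomorphism $\cO:\PoM_g\to\QoM_g$ \cite{CF1,CF2}. The two flows therefore have the same invariant measures, and one would like to list them, as Ratner did for unipotent flows \cite{Ra}.

For $P$ this was done by Eskin and Mirzakhani \cite{EM}. For $U$, complete answers are known for branched covers of Veech surfaces \cite{EMWM} and for the eigenform loci in genus two \cite{CW,BSW}, and there is a weaker classification in rank one \cite{CWY}. Other parts of Ratner's theory fail: orbit closures can have fractional dimension, already in genus two \cite{CSW}, and limits of ergodic measures need not be ergodic \cite{CKS}. Calderon and Farre record the measure classification as a major open problem, and observe that all known examples are linear in period coordinates \cite{CF2}.

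The horocycle flow preserves horizontal saddle connections and their lengths. Cutting along them leaves cylinders, on which the flow is a rotation, and surfaces with horizontal boundary and minimal horizontal foliation. We classify the invariant measures on the pieces of the second kind. When the boundary is nonempty, $\SL_2\RR$ does not act on these pieces.

Fix a type of translation surface with horizontal boundary, and fix the lengths of its boundary edges. Its periods are a pair $(x,y)\in\hH\times H$. Here $H$ is the relative cohomology of the surface with each boundary component collapsed to a point. The space $\hH\supset H$ has one more coordinate $\rho$, the scale of the boundary, and $\rho(x)=1$. If the boundary is empty, then $\hH=H$ and conditions on $\rho$ are void. See \S\ref{sec:background} for details.

Let $\cL$ be an invariant subvariety of the stratum of collapsed surfaces, with real tangent bundle $W\subset H$. Let $\Omega\subset\hH/W$ be a \emph{compact} orbit closure of the monodromy of $\cL$, on which $\rho=1$. It is an orbit of a compact linear group, so it has a Haar measure. The {\bf twisted affine measure} $\nu_{\cL,\Omega}$ lives on surfaces obtained from those of $\cL$ by changing $x$ alone. In period coordinates, it is the average over $v\in\Omega$ of Lebesgue measure on
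\begin{equation}\label{eq:sheet}
\{(x,y)\in (v+W)\times W:\ \text{the area is }1\}.
\end{equation}
We construct it and prove that it is finite in \S\ref{sec:reduced}.

\begin{maintheorem}\label{thm:A}
Consider the moduli space of unit area translation surfaces with horizontal boundary of a given type and given edge lengths. The ergodic $U$-invariant probability measures that give no mass to surfaces with an interior horizontal saddle connection are exactly the twisted affine measures. All of them are weakly mixing.
\end{maintheorem}

Call a component of a measured lamination {\bf irrational} if it is not a closed curve.

\begin{maintheorem}\label{thm:B}
Let $\mu$ be an ergodic earthquake-invariant probability measure on $\PoM_g$, and let $k$ be the number of irrational components of its typical lamination. Then $\cO_*\mu$ is obtained, by gluing in a fixed pattern, from a joining of $k$ twisted affine measures and the Haar measure on a coset of a torus of cylinder twists. If $k\le 1$, this joining is the product measure.
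\end{maintheorem}

A non-orientable component is described here by its orientation cover.

\begin{maintheorem}\label{thm:C}
Every ergodic earthquake-invariant probability measure on $\PoM_2$ is the pullback under $\cO$ of one of the following:
\begin{enumerate}
\item Haar measure on a coset of a torus of twists;
\item the product of a twisted affine measure and such a Haar measure, where the torus may be a point;
\item a homogeneous measure on a space of pairs of slit tori, which are glued directly or through a cylinder.
\end{enumerate}
\end{maintheorem}

\begin{remark}
For $g\ge3$ and $k\ge2$, we identify the law of each component but do not determine the joinings. This is the part of the classification problem that we leave open.
\end{remark}

\begin{remark}
Solan has announced a proof of Forni's conjecture that expanding horocycle arcs of closed surfaces equidistribute \cite{So,Fo2}; see also \cite{CK}. This is the closest work we know of, and it bears on the case of empty boundary. We do not use it.
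\end{remark}

\section{Applications}

Taking $\Omega=\{0\}$ gives the affine measures. If $\Omega$ is the image of a flat section of $\hH$, one gets the familiar pushes of affine measures by real Rel or by opening a horizontal slit \cite{BSW,CF2}. In general there is no such section.

\begin{example}
Let $\cL$ be a whole stratum component, so that $W=H$ and $\Omega$ is a point. Suppose that some boundary component has nonzero holonomy. Pushing it around a loop adds a nonzero multiple of the dual class of that loop to $x$. Hence no vector of $\hH$ with $\rho=1$ has bounded monodromy orbit. This already happens in $\cH(1,1)$, for the complement of a horizontal cylinder bounded by one saddle connection at each zero.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The horizontal foliation of $\cO(X,\lambda)$ is $\lambda$. Its cylinders correspond to closed leaves, and its minimal components to irrational components. Lift $\cO_*\mu$ to an ergodic measure on the finite cover of its stratum where the horizontal separatrices of the orientation cover are labeled.

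The pattern and lengths of the horizontal saddle connections, and the types and areas of the complementary pieces, are $U$-invariant. They are therefore constant. The surface is then determined by the twists of its cylinders and by its $k$ other pieces. We rescale these to unit area, after passing to the orientation cover where necessary. The deck involution is determined by the labels, so nothing is lost.

Theorem \ref{thm:A} applies to each piece, and the twists move by a linear flow on a torus. The last assertion holds because a weakly mixing flow is disjoint from every rotation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If $k\ge2$ in genus two, then $k=2$ and both irrational components fill one-holed tori. Each piece is a flat torus with a horizontal slit of fixed length, so it is determined by a lattice. There is at most one cylinder. The measure thus lives on $(\SL_2\RR/\SL_2\mathbb Z)^2$, or on its product with a circle, and it is homogeneous by \cite{Ra}.
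\end{proof}

In particular, the fractal orbit closures of \cite{CSW} have no counterpart among measures.

\begin{corollary}
Every ergodic $U$-invariant probability measure on $\QoM_2$ is in the volume class of a countable union of analytic submanifolds of a stratum, all of one dimension.
\end{corollary}

\section{Outline of the paper}

Let $\mu$ be a measure as in Theorem \ref{thm:A}, and put $\mu_t=(g_t)_*\mu$. The boundary shrinks as $t\to-\infty$. In Part \ref{part:1} we show that almost every backward orbit converges to a single invariant subvariety $\cL$, that $y\in W$, and that $y$ is Diophantine within $W$. The recurrence arguments follow the pattern of \cite{EMM,CE}, and the use of heights is in the spirit of \cite{LMMS}.

In Part \ref{part:2} we prove invariance under the horizontal directions of $W$. The overall scheme, consisting of a closing lemma, a dimension estimate and an $L^2$ estimate, is familiar from \cite{LMW,BH}. Our dimension estimate uses no projection theorem. At a suitable time, $x$ and $y$ are nearly independent, much as in \cite{BPS}. Repeatedly resampling $y$ and moving $x$ to $x+sy$ then gives almost full dimension (\S\ref{sec:spread}). To carry this forward in time, we show that entropy averaged over scales is almost a convex function of the metric, and we use that the Hodge metric is harmonic (\S\ref{sec:monotone}). The $L^2$ estimate comes from shearing, as in \cite{Ma}, and needs no action of $\SL_2\RR$ (\S\ref{sec:invariance}).

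In Part \ref{part:3} we determine the law of $x$ modulo $W$. The last step is a non-degeneracy statement for the Kontsevich--Zorich cocycle, related to the positivity of variance studied in \cite{AF}.

\part{Renormalization}\label{part:1}

\section{Background}\label{sec:background}

The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Bordered surfaces}
A {\bf bordered surface} is a compact connected translation surface $S$ whose boundary, possibly empty, is a union of horizontal saddle connections. It comes with a nonempty finite set $\Sigma$ of vertices that contains the cone points. We require that a horizontal separatrix enter the interior from each boundary component. This holds for all the pieces considered above other than cylinders. Vertices, boundary edges and separatrices are labeled. A saddle connection is {\bf interior} if it is not a boundary edge.

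Let $\hH\subset H^1(S,\Sigma;\RR)$ consist of the classes $a$ whose values on the boundary edges are $\rho(a)$ times the prescribed ones, for some $\rho(a)\in\RR$. Put $H=\ker\rho=H^1(S,\partial S\cup\Sigma;\RR)$. If $\partial S$ is empty, put $\rho=0$. There is an intersection pairing $\langle\cdot,\cdot\rangle:\hH\times H\to\RR$, and a surface $z=(x,y)$ has area $\langle x,y\rangle$. Areas will always lie in $[1/4,4]$. Write $p:H\to\Ha=H/R$ for the quotient by the radical, and set
\[
y^\perp=\{a\in\hH:\langle a,y\rangle=0\},\qquad
x^\perp=\{b\in H:\langle x,b\rangle=0\},\qquad
N_a=\langle a,\cdot\rangle\, a .
\]

Let $\cY$ be the space of surfaces of the given type with any scale $\rho\ge0$. The locus $\cH=\{\rho=0\}$ consists of the collapsed surfaces. It is a finite cover of a stratum with marked points, and the universal cover $G$ of $\SL_2\RR$ acts on it. The group $P$ acts on all of $\cY$.

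The periods $(x,y)$ are linear charts on $\cY$, up to and including $\cH$. To see this near $\cH$, triangulate a collapsed surface by non-horizontal edges, using auxiliary vertices. Do so finely enough that each half-plane sector at a vertex contains a corner of a triangle, and replace these corners by short horizontal sides. Compare the horizontal breaking up of zeros in \cite{CF2}.

Let $\sys(z)$ be the minimum of $1/2$ and the lengths of the interior saddle connections. If $\rho\to0$ while $\sys$ stays bounded below, the boundary components shrink to distinct points, and a subsequence converges in these charts to a point of $\cH$.

Following \cite{AGY}, put
\[
\|a\|_z=|\rho(a)|+\sup_\gamma |a(\gamma)|/|\gamma|,
\]
where $\gamma$ runs over the interior saddle connections. On compact sets this is equivalent to a coordinate norm, since a saddle connection of length $L$ crosses $O(L)$ polygons. We always transport classes by the flat connection, so that
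\begin{equation}\label{eq:trivial}
\|a\|_{gz}\le\|g\|\,\|a\|_z\qquad(g\in P).
\end{equation}
Subquotients and tensor constructions carry the induced norms. We write $B$ for parallel transport, viewed as a map between normed spaces.

\subsection{Invariant subvarieties}
An invariant subvariety $\cL\subset\cH$ is a closed, immersed, irreducible linear manifold modeled on $W\times W$. Its unit area locus $\cL^1$ carries the ergodic affine probability measure $\nu$.

For a flat bundle $\cV$ over $\cL$ and $\lambda\ge0$, let $\cV_\lambda$ consist of the vectors whose exponent is at most $\lambda$ in almost every direction of the Teichm\"uller disk. This is a measurable $G$-invariant subbundle. The spectrum of such a subbundle is symmetric, so $\cV_0$ is the largest one with only zero exponents. We use the following results.

\begin{enumerate}
\item[(F1)] There are countably many invariant subvarieties. Every $P$-invariant probability measure on $\cH^1$ is a convex combination of their affine measures \cite{EM,EMM}.
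\item[(F2)] The exponents $\pm1$ of $\Ha$ are simple, and the others lie in $(-1,1)$ \cite{Fo1}. The same then holds for $H$ and $\hH$.
\item[(F3)] The bundle $W$ is defined over a totally real number field $\kk$. The Galois conjugates $pW^\sigma$ are symplectic and mutually orthogonal, and have no zero exponents \cite{Wr,Fi1,Fi2}. The flat bundle $\Ha$ is semisimple. The Forni bundle $F=(\Ha)_0$ is a flat sub-Hodge structure with bounded monodromy, orthogonal to $pW$ \cite{AEM}.
\item[(F4)] On $W^\perp=\{b\in H:\langle W,b\rangle=0\}$, the algebraic hull of the $G$-action is the Zariski closure of the monodromy \cite[Theorem 1.1]{EFW}. Thus a measurable $G$-invariant subbundle of a flat subquotient of $W^\perp$, or of its dual, is almost everywhere invariant under monodromy.
\item[(F5)] An isotropic $G$-invariant subbundle of $\Ha$ has only zero exponents. On a strongly irreducible subbundle, the cocycle over the random walk on $\SL_2\RR$ is measurably conformal on its top Oseledets space \cite[Appendix A and Theorem C.4]{EM}.
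\item[(F6)] Suppose a finite measure on $\cL^1$ has the affine volumes as its conditionals on strong unstable leaves, and gives no mass to surfaces with horizontal saddle connections. Then it is a multiple of $\nu$ \cite[Theorem 1.2]{SSWY}.
\end{enumerate}

\subsection{The walk and subharmonicity}
Let $s_n$ be independent random variables with a fixed smooth density supported in $[0,1]$. The {\bf walk} is $z_{n+1}=g_1u_{s_n}z_n$. Thus $z_n=g_nu_sz_0$, where $s$ has a density $\chi_n$ supported in $[0,2]$ and uniformly bounded in $C^2$. A stationary measure for the walk is invariant under $U$ and $g_1$. On $\cH^1$ it is a convex combination of affine measures, by (F1) and the $U$-ergodicity of those measures.

Fix $z\in\cH$. Let $h(s,t)$ be a family of inner products on a fixed vector space. Assume it is built by sums, duals and tensor operations from constant inner products, from the pullback of the Euclidean product on $\RR^2$ by $g_tu_s$, and from Hodge inner products at $g_tu_sz$ on flat sub-Hodge structures of $\Ha$. Period maps are holomorphic, and Siegel space is totally geodesic in the symmetric space of inner products. So $h$ is a harmonic map of the variable $s+ie^{-2t}$, and it is Lipschitz for the hyperbolic metric.

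\begin{lemma}\label{lem:jensen}
Let $\Psi$ be a smooth function on the space of inner products, with gradient at most $1$ and Hessian at least $-\eta$. Then
\[
\int\Psi(h(s,n))\chi_n(s)\,ds\ge\Psi(h(0,0))-C(1+\eta n).
\]
\end{lemma}

\begin{proof}
Put $r=e^{-2t}$, $\phi=\Psi\circ h-\Psi(h(0,0))$, and $m(r)=\int\phi\chi_n\,ds$. Harmonicity gives $\phi_{ss}+\phi_{rr}\ge-C\eta r^{-2}$. Integrating by parts in $s$, we get $m''\ge-C(1+|\log r|)-C\eta r^{-2}$. Since $m(1)$ and $m'(1)$ are bounded, two integrations give the claim.
\end{proof}

\section{Recurrence}

We first check that the nondivergence argument of Minsky and Weiss \cite[\S6]{MW} is unaffected by short boundary edges.

\begin{lemma}\label{lem:nondiv}
There is an $\alpha>0$ with the following property. Let $J$ be an interval, and suppose that each interior saddle connection has length at least $1$ on some $u_sz$ with $s\in J$. Then
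\[
|\{s\in J:\sys(u_sz)<\eps\}|\le C\eps^\alpha|J|.
\]
\end{lemma}

\begin{proof}
Let $b$ bound the number of disjoint saddle connections, and put $L_k=\eps^{1-k/(2b+2)}$. Suppose $\sys(u_sz)<\eps$. Take the largest $k$ for which there are $k$ disjoint saddle connections of length at most $L_k$, not all on the boundary.

The triangles that they bound have small total area, and the interior of $S$ is connected. So some interior member $\gamma$ of the system is not flanked by two such triangles. By the combination lemma of \cite{KMS} (see \cite[Lemma 6.2]{MW}), a saddle connection $\gamma'$ crossing $\gamma$ produces a new saddle connection, disjoint from the system, of length $O(L_k+|\gamma'|)$. That lemma only pulls arcs tight, so it applies when the boundary is geodesic. Maximality of $k$ gives $|\gamma'|\ge cL_{k+1}$. We say that $\gamma$ is $k$-isolated at time $s$.

For each $\gamma$ that is $k$-isolated at some time, consider the interval $J_\gamma\subsetneq J$ on which $|\gamma|<cL_{k+1}$. If $s\in J_\gamma\cap J_{\gamma'}$, and $\gamma$ and $\gamma'$ are isolated at times on the same side of $s$, then they are disjoint. So these intervals overlap at most $2b$ times. Finally, $|\gamma|\le L_k$ on at most a proportion $CL_k/L_{k+1}$ of $J_\gamma$. Sum over $\gamma$ and $k$.
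\end{proof}

It follows that $\PP(\sys(z_n)<\eps)\le C\eps^\alpha$ once $n\ge\log(C/\sys(z_0))$. Fix $\eps_0$ with $C\eps_0^\alpha<1/2$, and call $z$ {\bf thick} if $\sys(z)\ge\eps_0$.

Call a quantity {\bf moderate} at $z$ if it lies between $\sys(z)^{C}$ and $\sys(z)^{-C}$. If $\rho$ is at most a large power of $\sys(z)$, then an element of $P$ of moderate norm takes $z$ into a fixed compact set. Pulling back with \eqref{eq:trivial} gives the following facts in this range.
\begin{itemize}
\item There is a chart of moderate radius about $z$, and $\eps^{-C}$ such charts cover the region $\sys\ge\eps$.
\item Throughout such a chart, our norms and the Hodge norms agree, up to moderate factors, with the coordinate norms of an integral basis.
\end{itemize}

\begin{lemma}[Drift]\label{lem:drift}
There is a $C_1$ with the following property. Let $\mathcal X$ be a $P$-space over $\cY$, let $\mathcal X'\subset\mathcal X$, and let $\phi:\mathcal X\to\RR$ change by at most $1$ in each step of the walk. Suppose there is an $n_0$ such that, from every thick $\xi_0\in\mathcal X'$, we have $\EE[\phi(\xi_n)-\phi(\xi_0)]\ge C_1$ for some $n\le n_0$. Then there is a $\beta>0$ such that, from any $\xi_0$,
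\[
\PP\big(\phi(\xi_m)-\phi(\xi_0)\le\beta m,\text{ and all thick }\xi_i\text{ with }i\le m\text{ lie in }\mathcal X'\big)\le C\sys(\xi_0)^{-\alpha/2}e^{-\beta m}.
\]
\end{lemma}

\begin{proof}
Run the walk for $\lceil\log(C/\sys)\rceil$ steps, and repeat this trial until it ends at a thick point. Each trial succeeds with probability at least $1/2$, and the length of the next trial has a uniform exponential tail. So the waiting time has an exponential moment bounded by $C\sys(\xi_0)^{-\alpha/2}$.

After the first wait, divide the walk into blocks. Each consists of the $n$ steps given by the hypothesis, followed by a wait. The mean wait is bounded independently of $n_0$. For large $C_1$, the increment of $\phi$ over a block therefore has conditional mean at least $1$. The increments and the block lengths have uniformly bounded conditional exponential moments. Chernoff's inequality completes the proof.
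\end{proof}

We verify the hypothesis by compactness. Suppose that $\mathcal X'$ can be taken to be an arbitrarily small neighborhood of a compact set of states over the thick part of $\cH$. Then it suffices that the expected increment be unbounded above at each of these states. Indeed, passing to a limit with $n$ fixed changes norms by moderate factors, and so changes the expected increment by $O(1)$, uniformly in $n$.

\begin{lemma}\label{lem:hyp}
There is a $\kappa>0$ such that, if $e^m\rho(z_0)\le1$, the transport $B$ from $z_0$ to $z_m$ satisfies
\begin{equation}\label{eq:hyp}
\|B\|_{\hH/\RR y}\le e^{(1-\kappa)m}
\quad\text{and}\quad
\|B^{-1}\|_{y^\perp}\le e^{(1-\kappa)m}
\end{equation}
outside an event of probability $C\sys(z_0)^{-\alpha/2}e^{-\kappa m}$.
\end{lemma}

\begin{proof}
For a walk in $\cH$, the time averages of the laws of $z_n$ are tight and their limits are stationary. By subadditivity, the upper growth rate of $\EE\log\|B\|$ on an invariant bundle is at most the mean top exponent for one of these limits. For $\hH/\RR y$ and for the dual of $y^\perp$, this is less than $1$ by (F2). On each of these bundles, multiply the action of $g_t$ by $e^{-t}$. Apply Lemma \ref{lem:drift} to a multiple of $-\log\|\cdot\|$ and to the vectors of a basis. The boundedly many steps on which $\rho$ is not small only affect the constants.
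\end{proof}

From now on, $\mu$ is a measure as in Theorem \ref{thm:A}. Lemma \ref{lem:nondiv}, applied to long intervals, gives
\begin{equation}\label{eq:tight}
\mu_t(\sys<\eps)\le C\eps^\alpha\qquad\text{for all }t.
\end{equation}
Choose $z=z_0$ with law $\mu$, independently of the $s_n$, and define $z_n$ for $n<0$ by running the recursion backwards. By $U$-invariance, $z_n$ has law $\mu_n$, and $s_n$ is independent of $(z_i)_{i\le n}$. So this is again a walk. It differs from $g_nz$ by a bounded element of $U$, and we pass freely between the two. By Borel--Cantelli, almost surely, for all sufficiently negative $n$,
\begin{equation}\label{eq:as}
\sys(z_n)\ge|n|^{-C},\qquad\text{and \eqref{eq:hyp} holds on }[n-m,n]\text{ for all }m\ge\sqrt{|n|}.
\end{equation}

If \eqref{eq:as} holds, then the {\bf translate} $z+a=(x+a,y)$ is defined for every $a\in y^\perp$ with $\rho(x+a)\ge0$. Indeed, the displacement is exponentially small at $g_nz$, so we can translate in a chart there and flow back. The same applies to almost every point for an affine measure.

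\section{The limiting subvariety}

\subsection{Convergence of backward orbits}
By the {\bf empirical measures} of the walk we mean $\frac1N\sum_{-N\le n<0}\delta_{z_n}$. Their limits are almost surely stationary, by the law of large numbers for martingale differences.

\begin{proposition}\label{prop:limit}
There are an invariant subvariety $\cL$ and a $\beta>0$ such that the following hold almost surely. The empirical measures converge to $\nu$. For all sufficiently negative $n$, the point $z_n$ is within $e^{\beta n}$ of a sheet of $\cL$. The tangent space $W$ of this sheet is parallel along the orbit and contains $y$.
\end{proposition}

\begin{proof}
Let $\cL'$ be an invariant subvariety or the empty set, and let $\delta$ be the minimum of $1$ and the path distance to $\cL'$. Where $\delta\ne0$, the increments of $\log\delta$ are bounded, by \eqref{eq:trivial}.

At a point of $\cL'$, a normal vector $(a,b)$ is sent by $g_nu_s$ to one with first coordinate $e^n(a+sb)$. The normal bundle $\hH/W$ is a quotient of $y^\perp$. By Lemma \ref{lem:hyp}, the expected logarithmic growth is at least $cn-O(1)$, simultaneously for the finitely many sheets through the point. So Lemma \ref{lem:drift} applies to $\log\delta$ on a set $\{\delta<\eps_1\}$.

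Call $n$ a renewal if $z_n$ is thick and $\delta(z_n)\ge\eps_1$. Given the past up to time $n-m$, the probability that $n-m$ is the last renewal before $n$ is at most $Ce^{-cm}$. To count such $n$ in $[-N,0]$, use Azuma's inequality along residue classes modulo $m$ when $m\le N^{1/10}$, and a union bound otherwise. Almost surely, the times whose last renewal was at least $m_0$ steps earlier have upper density at most $Ce^{-cm_0}$.

If there are arbitrarily early renewals, it follows that no mass escapes and that no limit of the empirical measures charges $\cL'$. For $\cL'=\emptyset$ there are such renewals, by \eqref{eq:tight} and the bound on waiting times. So every limit is a convex combination of affine measures.

Suppose that the affine measure of $\cL'$ occurs in some limit. Then there are no early renewals. Lemma \ref{lem:drift} on $[2n,n]$ and Borel--Cantelli show that $\delta(z_n)$ decays exponentially. Hence every limit is supported in $\cL'$. This holds for each $\cL'$ that occurs, so only one occurs, say $\cL$. It is a $U$-invariant function of $z$, hence constant.

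Exponentially close points lie in a common chart by \eqref{eq:as}, so the approximating sheet can be followed along the orbit. It is unique because the self-intersection locus is $\nu$-null. By \eqref{eq:trivial}, the distance from $y$ to $W$ does not increase along $g_t$. It tends to zero as $t\to-\infty$, so it vanishes.
\end{proof}

In particular, $z$ is a translate of a point $\bar z\in\cL^1$, and their backward orbits are asymptotic. We use this to regard flat bundles over $\cL$ as bundles over $(\cY,\mu)$. The next lemma is in the spirit of \cite{CE,BEW}.

\begin{lemma}\label{lem:sections}
Let $\cV$ be a flat subquotient of a tensor construction on $\hH$ over $\cL$. If $\cV_0=\cV$, then almost surely the transport from $z_{-n}$ to $z_0$ and its inverse have norm $e^{o(n)}$. If $w$ is a nonzero $U$-invariant measurable section of $\cV$ over $\mu$, defined up to sign, then the following hold almost surely.
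\begin{enumerate}
\item If $\cV_0=0$, then $\|w\|_{z_n}$ decays exponentially as $n\to-\infty$. If $\cV$ is also $G$-irreducible, the rate is its top exponent.
\item If $\|w\|_{z_n}\ge e^{-o(|n|)}$, then every limit of the empirical measures of $(z_n,[w])$ is carried by $\PP\cV_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from equidistribution and subadditivity.

A limit of the empirical measures on $\PP\cV$ is stationary, and its mean exponent is the corresponding limit of $-\frac1N\log\|w\|_{z_{-N}}$. Average it over $g_{[0,1]}$ and take a $P$-ergodic component. This projects to $\nu$, so its exponent $\lambda$ is one of the finitely many exponents of $\cV$. By $U$-invariance, almost every vector has exponent $\lambda$ in almost every direction. So $\lambda\ge0$ and the component is carried by $\PP\cV_\lambda$. Both claims follow.
\end{proof}

\subsection{Reduction}
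The kernel of $\hH\to(W^\perp)^*$ is the sum of $W$ and the space of classes that vanish on closed curves. Monodromy acts trivially on the latter. Let $\cV$ be the image of this map. By (F4), $\cV_0$ is the largest flat subbundle whose composition factors have only zero exponents.

Let $\hW\subset\hH$ be the preimage of $\cV_0$, and put $Z=p^{-1}F$. Then $\hW$ is flat, and
\[
\hW\cap H=W+Z,\qquad(\hH/\hW)_0=0 .
\]
The composition factors of $\hW/W$ and of $Z$ have bounded monodromy. Call $\mu$ {\bf reduced} if $x\in\hW$ almost surely.

\begin{lemma}\label{lem:reduce}
There is a $U$-invariant measurable section $a$ of $W^\perp$ such that $x-a\in\hW$. The law of $z^\flat=z-a$ is therefore a reduced ergodic measure with the same $\cL$.
\end{lemma}

\begin{proof}
The section $v'=x\bmod\hW$ is $U$-invariant. It is either zero or decays exponentially in the past, by Lemma \ref{lem:sections}. So if the boundary is nonempty, $\rho$ cannot descend to $\hH/\hW$. In all cases we get $\hH/\hW=W^\perp/Z$.

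Choose lifts $a_n\in W^\perp$ of $v'$ with $\|a_n\|_{z_n}\le e^{-c|n|}$ for $n$ sufficiently negative. Then $a_{n-1}-a_n$ lies in $Z$, so its norm at $z_0$ is at most $e^{-c|n|+o(|n|)}$. Thus $a_n$ converges. The same estimate shows that the limit does not depend on the choices, so it is $U$-invariant.
\end{proof}

\subsection{Exact relations}
The {\bf height} of a rational subspace is the norm of a primitive integral generator $w$ of its top exterior power.

\begin{proposition}\label{prop:exact}
The following hold almost surely.
\begin{enumerate}
\item A rational subspace of $\End(\Ha)$ that contains $N_{py}$ contains $N_a$ for all $a\in pW$.
\item No proper subspace of $W$ defined over $\kk$ contains $y$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The smallest rational subspace containing $N_{py}$ is $U$-invariant. Let $w$ be its generator. By \eqref{eq:as} and Lemma \ref{lem:sections}, the limit measures of $[w]$ have exponent zero.

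For a $P$-invariant measure on the projective bundle, the mean hyperbolic Laplacian of the logarithm of the Hodge norm is half the exponent. This function is subharmonic, so here it is harmonic on almost every disk. Its Laplacian vanishes only if the vector is an eigenvector of both symmetric operators $S_1,S_2$ that represent the derivative of the Hodge inner product. The Higgs field $S_1+iS_2$ is nilpotent, so both eigenvalues vanish. The limit measures are therefore carried by the spaces $\mathcal K$ of vectors whose Hodge product with every flat vector is constant on the disk.

The dimension of $\mathcal K$ is $G$-invariant and upper semicontinuous. So $\mathcal K$ is a continuous bundle on an open invariant subset of $\cL^1$ containing every point with dense orbit, including $\bar z$. Along the backward orbit of $\bar z$, the orthogonal projection of $w$ to $\mathcal K$ has constant norm, and the angle between $w$ and $\mathcal K$ is small at most times. Hence the height is bounded at most times.

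Some fixed rational subspace thus occurs in some fixed chart with positive upper density. By Proposition \ref{prop:limit}, it contains $N_{py'}$ for a set of $y'\in W$ of positive Lebesgue measure. This proves (1).

(2) Let $W'$ be the smallest subspace defined over $\kk$ that contains $y$. The span of the $N_a$, for $a$ in the conjugates of $pW'$, is rational. By (1) and (F3), $pW'=pW$.

Suppose $W'\ne W$. The annihilator of $W'$ in $W^*$ embeds in the trivial bundle $(R\cap W)^*$, and its image is constant by ergodicity. We obtain a $U$-invariant $\kk$-rational functional $\ell$ that kills $y$ and has a fixed nonzero restriction to $R\cap W$. Its denominator is constant along the orbit.

Apply Lemma \ref{lem:sections}(2) to each conjugate $\ell^\sigma$. By (F3), the limit measures give no mass to $\PP(pW^\sigma)^*$. So all the $\ell^\sigma$ are bounded at most times, and one fixed functional occurs with positive upper density. Then $\nu$ charges a hyperplane, which is absurd.
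\end{proof}

\subsection{Approximate relations}

\begin{proposition}\label{prop:dioph}
There is a $K$ such that the following holds almost surely, for all sufficiently negative $n$. If a rational subspace $\cA\subset\End(H)$ has height $h$ at $z_n$ and does not contain $N_y$, then at $z_n$
\[
\dist(N_y,\cA)\ge\max\big(h,e^{\sqrt{|n|}}\big)^{-K}.
\]
\end{proposition}

\begin{proof}
Work in $\cV=\Hom(H,\hH)$. Let $\mathfrak t\subset\cV$ be the span of $N_x,N_y,N_{x+y}$, on which $P$ acts as on $\Sym^2\RR^2$. For a subspace $\cA$ with generator $w$, put
\[
h=\|w\|,\qquad q=\|w\wedge N_y\|,\qquad D=\max_{a\in\{x,y,x+y\}}\|w\wedge N_a\|.
\]
Then $q\le D$, and $D\le h$ up to a moderate factor.

\emph{Drift of $h$.} Start the walk in $\cH$. The filtration $R\subset H$ induces one on the exterior powers of $\End(H)$. Apply Lemma \ref{lem:jensen} to the logarithm of the norm of the leading graded part of $w$, which is a convex function of the inner product. This shows that $\EE\log h$ is bounded below. So Lemma \ref{lem:drift} applies to $\log h+\eps n$ for every $\eps>0$, where $\rho$ is small.

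\emph{Drift of $D$.} We claim that Lemma \ref{lem:drift} applies to $\log D$ where $\rho$ and $q/h$ are small. A limit state consists of $z\in\cH$, a real subspace $\cA\ni N_y$, and a nonzero map $\Phi:\mathfrak t\to\cV/\cA$ obtained by normalizing the projections. Along $g_nu_s$, the ratio $D/h$ is multiplied by at least $ce^{2n}\|\Phi(N_{x+sy})\|_{z_n}$.

If $\mathfrak t\subset\cA$, then $\cV/\cA$ is a quotient of $\cV/\mathfrak t$, whose exponents lie in $(-2,2)$ by (F2). As in Lemma \ref{lem:hyp}, $\EE\log(D/h)$ grows linearly.

If $\mathfrak t\not\subset\cA$, then $\EE\log(D/h)$ is bounded below by \eqref{eq:trivial}. For compatible generators,
\[
h(\cA)\,h(\mathfrak t)\ge c\,h(\cA\cap\mathfrak t)\,h(\cA+\mathfrak t).
\]
Here $h(\mathfrak t)$ is moderate, and $\EE\log h(\cA+\mathfrak t)$ is bounded below as before. The generator of the proper nonzero subspace $\cA\cap\mathfrak t$ of $\Sym^2\RR^2$ grows like $e^{2n}$ times a nonzero polynomial in $s$. So $\EE\log h$ grows linearly. This proves the claim.

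\emph{Induction.} We induct on $\dim\cA$, the zero subspace being trivial. Put $j=\max(\log h,\sqrt{|n|})$, and call $\cA$ \emph{close} at time $n$ if $0<q\le e^{-C_0j}$.

Suppose that two distinct close subspaces have the same value of $\lceil j\rceil$. Their intersection has height at most $e^{Cj}$, and is at a nonzero distance at most $e^{(C-C_0)j}$ from $N_y$. For large $C_0$, this contradicts the inductive hypothesis. So at each early time there is at most one close subspace for each value of $\lceil j\rceil$.

Follow such a subspace for $m\ge cj$ steps. Outside an event of probability $Ce^{-c'm}$, if it stays close, then $\log h$ falls by at most $\eps m$ and $\log D$ rises by at least $\beta'm$. Here $\beta'$ does not depend on $\eps$. These probabilities are summable over $m$, $\lceil j\rceil$ and the starting time. So almost surely there is no exception with a sufficiently early starting time.

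Now let $\cA$ be close at an early time $n$. By \eqref{eq:trivial}, $q/h$ is bounded below in the past, so $\cA$ was not always close. Let $n-m$ be the start of its current run of close times, and let $j_0$ be the value of $j$ then. At that time $\log D\ge\log q\ge-C_0j_0-O(1)$. We claim that $j\ge c(j_0+m)$ at time $n$.
\begin{itemize}
\item If $m<cj_0$, this follows from the bound on increments.
\item If $m\ge2(C_0+1)j_0/\beta'$, the growth of $D$ gives $\log h\ge\beta'm/2$.
\item In between, the drift of $h$ gives $j\ge j_0/2$, provided that $\eps$ is small.
\end{itemize}
Hence $-\log q\le C_0j_0+Cm+O(1)\le Cj$ at time $n$. Since $\dist(N_y,\cA)\asymp q/h$, this completes the induction.
\end{proof}

\part{Entropy}\label{part:2}

In this part, $T$ is a large integer and $d=\dim W$. An event is {\bf typical} if its probability tends to $1$ as $T\to\infty$. We write $\sH$ for entropy and $\sI$ for mutual information. Constants $C$ and $c$ do not depend on the parameter $\eps$ used below.

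We lift $\mu$ to the covering space of $\cY$ that records the flat subspaces $W$ and $Z$. Cover a compact part of $\cL^1$ by finitely many charts of this space, each with an integral basis and a Euclidean norm $|\cdot|$. Let the compact part grow so slowly with $T$ that the number of charts and all associated constants are $O(\log T)$. By \eqref{eq:tight} and Proposition \ref{prop:limit}, the point $g_tz$ typically lies well inside one of these charts, uniformly for $t\le-\sqrt T$.

\section{Almost full dimension at one time}\label{sec:spread}

\subsection{A closing lemma}

\begin{proposition}\label{prop:frostman}
There are an $\omega>0$ and typical sets $\mathcal G_t$, for $t\in[-2T,-T]$, with the following property. In each chart, for every proper subspace $W'\subset W$ and every $\ell\in[T^{3/4},T]$,
\[
\mu_t\{z\in\mathcal G_t:\dist(y,W')\le e^{-\ell}\}\le e^{-\omega\ell}.
\]
\end{proposition}

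\begin{proof}
Let $\mathcal G_t$ be the set where \eqref{eq:as} and Propositions \ref{prop:exact} and \ref{prop:dioph} are in force at time $t$. We prove the bound by induction on $k=\dim W'$, with an exponent $\omega_k$ and for $\ell\ge3^kT^{2/3}$. The case $k=0$ is trivial. Suppose that the set $E$ in question has measure greater than $e^{-\omega_k\ell}$.

A return $z,u_sz\in E$ determines an integral transport matrix $\gamma$ on $H$. Call $\gamma$ \emph{popular} if it occurs for a set of $z\in E$ of measure greater than $e^{-\omega_{k-1}\ell/3}$.

A popular $\gamma$ of norm at most $e^{\ell/10}$ takes unit vectors of $W'$ to within $e^{-\ell/2}$ of $W'$. Otherwise, some unit functional $\varphi$ vanishing on $W'$ has $|\varphi\gamma|_{W'}|\ge e^{-\ell/2}$. Whenever $\gamma$ occurs, $y$ then lies within $e^{-\ell/3}$ of $W'\cap\ker\varphi\gamma$. This contradicts the inductive hypothesis.

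Choose constants $1\ll D_1\ll D_2$, and then take $\omega_k$ very small. Put $Q_i=\exp(D_2^i\omega_k\ell)$, and let $\cA_i$ be the span of the popular matrices of norm at most $Q_i$. For some $1\le i\le(\dim H)^2+1$ we have $\cA_i=\cA_{i+1}$. Write $\cA=\cA_i$ and $Q=Q_i$. The height of $\cA$ is at most $Q^C$.

Put $L=Q^{D_1}$, and take a subset $E'\subset E$ of diameter at most $1/L$ and measure at least $L^{-C}$. Among the sets $u_{jL}E'$ with $0\le j\le3/\mu_t(E')$, two meet in measure at least $c\mu_t(E')^2$. This gives a return time $s\in[L,L^C]$, for which there are at most $L^C$ possible matrices. So one of them, say $\gamma$, is popular and has norm at most $Q_{i+1}$. Thus $\gamma\in\cA$.

Let $(x,y)$ and $(x',y')$ be the coordinates of the two ends of such a return. Then $\gamma y=y'$ and $\gamma x=x'-sy'$. Write $u_s=g_mu_1g_{-m}$ with $e^{2m}=s$. Applying \eqref{eq:hyp} to the two backward orbits shows that $\gamma$ has norm at most $s^{1-\kappa/2}$ on $x^\perp\cap y^\perp$. Also, $x$ is within $e^{-T/2}$ of $H$. Therefore
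\[
|\gamma/s-N_y|\le L^{-\kappa/3}.
\]
For large $D_1$, Proposition \ref{prop:dioph} gives $N_y\in\cA$.

Intersect $\cA$ with the rational space spanned by the $N_a$ for $a$ in the conjugates of $W$. The result $\cA'$ has height at most $Q^C$ and contains $N_y$. Its elements preserve $W$ and kill $R$. Proposition \ref{prop:exact}(1) gives $p(\cA'y)=pW$. The span of $\cA'W$ is defined over $\kk$ and contains $y$, so it equals $W$ by Proposition \ref{prop:exact}(2).

By Cramer's rule over $\kk$, every unit vector of $W$ is therefore a sum of boundedly many vectors $\xi\xi'y$, with $\xi,\xi'\in\cA'$ of norm at most $Q^C$. These operators are combinations of popular matrices with coefficients at most $Q^C$. So every unit vector of $W$ is within $Q^Ce^{-\ell/2}$ of $W'$. This is impossible when $\omega_k$ is small.
\end{proof}

\subsection{Resampling}
Let $\mu_t^+$ be the law of $(x,cy)$, where $(x,y)$ has law $\mu_t$ and $c$ is uniform in $[1,2]$. It is again $U$-invariant.

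\begin{proposition}\label{prop:spread}
For every small $\eps>0$ there is a $\theta>0$ with the following property. For all large $T$, there are integers $t\in[\theta T,T/8]$ and $t_1\in[-2T,-T/2]$ such that, after discarding mass $C\eps$ and moving points by at most $e^{-4t}$, the measure $\mu_{t_1}^+$ becomes a measure on $\cL$ with Lebesgue density at most $e^{C\eps t}$.
\end{proposition}

\begin{proof}
At each time, let the point choose a chart at random according to a Lipschitz partition of unity. Let $\pi$ be the orthogonal projection to $W$ in that chart. All the discrete variables below take $e^{O(T)}$ values, so atypical events affect their entropies by $o(T)$.

\emph{Step 1: a time at which $x$ and $y$ are nearly independent.}
For a time interval $I$, let $A_I$ record the charts at its two ends and the integral matrix of the geodesic flow between them. Put $N=\lceil\eps^{-3}\rceil$. Let $\Phi_j$ be the sum of $\sH(A_I)$ over the partition of $[-2T,-T]$ into $N^j$ equal intervals. Since $0\le\Phi_j\le CT$, there is a $j\le CN$ with $\Phi_{j+1}-\Phi_j\le T/N$.

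Put $\ell=N^{-j-1}T$ and $r=\kappa\ell/2$. Let $\mathsf x_I$ record the chart and $\pi x$, to precision $e^{-r}$, at the right end of $I$. By \eqref{eq:trivial} and Proposition \ref{prop:limit}, the pair $(A_I,\mathsf x_I)$ determines the corresponding data at the left end, up to entropy $o(T)$. If $J$ has level $j$ and $I$ runs over its subintervals of level $j+1$, the chain rule gives
\[
\sH(A_J)\le Cr+\sum_I\sH(A_I\mid\mathsf x_I)+o(T).
\]
Summing over $J$, we get $\sum_I\sI(A_I;\mathsf x_I)\le CT/N$. So some interval $I$ has $\sI(A_I;\mathsf x_I)\le C\eps^3r$. Let $t_0$ be its right end.

By \eqref{eq:hyp}, the most expanded image direction of $A_I$ determines the line $\RR y$ at time $t_0$ to within $e^{-r}$. At that time, put
\[
X=\pi x+e^{-r}\xi,\qquad Y=y/|y|+e^{-r}\xi',
\]
where $\xi$ and $\xi'$ are independent standard Gaussians in $W\cong\RR^d$. We regard the chart as part of $X$. Replacing rounding by Gaussian noise raises mutual information by at most $O(1)$, so $\sI(X;Y)\le C\eps^3r$.

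\emph{Step 2: $X$ has small density.}
Use Markov's inequality and Proposition \ref{prop:frostman}. Outside an event of probability $2\eps$, the conditional law of $Y$ given $X$ is at most $M\sigma$, where $M=e^{C\eps^2r}$. Here $\sigma$ is a fixed measure of mass at most $1$, which gives mass at most $e^{-c\eps r}$ to the $e^{-\eps r}$-neighborhood of any linear hyperplane.

Let $\zeta$ be independent and uniform in $[0,1/T]$. The law of $X+\zeta Y$ is within $o(1)$ of that of $X$ in total variation. Indeed, $\mu_{t_0}$ is $U$-invariant, $y$ is constant along $U$ in each chart, and the laws of the noise and of the chart change by $o(1)$.

Now start from a copy $X_0$ of $X$. Sample $Y_i$ from the conditional law given $X_{i-1}$, and set $X_i=X_{i-1}+\zeta_iY_i$. Each $X_i$ has the law of $X$ up to $o(1)$, and
\[
X_d=X_0+\zeta_1Y_1+\dots+\zeta_dY_d .
\]
Outside an event of probability $C\eps$, the joint law of $X_0$, the $Y_i$ and the $\zeta_i$ is at most $M^d$ times the product measure in which the $Y_i$ have law $\sigma$.

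For this product, $|\det(Y_1,\dots,Y_d)|\ge e^{-d\eps r}$ outside mass $de^{-c\eps r}=o(M^{-d})$. When the determinant is this large, integrating over the $\zeta_i$ gives $X_d$ a density at most $T^de^{d\eps r}$. So, outside mass $C\eps$, the variable $X$ has density at most $e^{C\eps r}$.

\emph{Step 3: flowing forward.}
Choose $b$ uniformly in a ball of radius $1/T$ in $W\cap x^\perp$. Outside mass $C\eps$, the point $(X,cy+b)\in\cL$ has density at most $e^{C\eps r}$. This bound is preserved by $g_m$.

Take $m=r/4+O(1)$ so that $t_1=t_0+m$ is an integer. Apply \eqref{eq:trivial} to $X-x$ and \eqref{eq:hyp} to $b$. The images of $(X,cy+b)$ and $(x,cy)$ are then typically within $e^{-\kappa m/2}$ of each other. Put $t=\lfloor\kappa m/8\rfloor$.
\end{proof}

\section{Entropy does not decrease}\label{sec:monotone}

\subsection{Convexity}
Let $X$ be a bounded random vector with law $\sigma$. For an inner product $h$, put
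\[
\sI_\sigma(h)=\sI(X;h^{1/2}X+\xi),
\]
where $\xi$ is an independent standard Gaussian. This differs by a dimensional constant from the entropy of $\sigma$ for a partition into unit cubes of $h$.

\begin{lemma}\label{lem:convex}
On the symmetric space of inner products, the function $\Psi_\sigma(h)=\frac1L\int_0^L\sI_\sigma(e^rh)\,dr$ has gradient $O(1)$ and Hessian at least $-O(1/L)$. The constants depend only on the dimension.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the conditional covariance of $X$ given the observation. The derivative formulas for the Gaussian channel \cite{PP} read
\[
d\sI_\sigma=\tfrac12\EE\tr(\Gamma\,dh),\qquad d\,\EE\Gamma=-\EE[\Gamma\,dh\,\Gamma].
\]
Normalize the base point to be the identity, and consider $h=e^re^{\vartheta S}$ with $S$ symmetric. Put $\Lambda=e^r\Gamma$. At $\vartheta=0$, comparison with the linear estimator gives $0\le\EE\Lambda\le1$, which bounds the gradient. Also,
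\[
2\,\partial_\vartheta^2\sI_\sigma=\EE\tr(\Lambda S^2-\Lambda S\Lambda S)\ge\EE\tr(\Lambda S^2-\Lambda^2S^2)=\partial_r\,\EE\tr(\Lambda S^2).
\]
The last expectation lies between $0$ and $\tr S^2$. Integrate over $r$.
\end{proof}

\subsection{Propagation}
Fix $\eps$, and take $t$ and $t_1$ from Proposition \ref{prop:spread}. On $H\otimes\RR^2$, define
\[
\|a\|_*=\max\big(e^{3t}\|a\bmod Z\|,\ e^{(1+\eps)t}\|a\|\big).
\]
This norm is coarser along $Z$, so that it barely sees $x\bmod W$ when $\mu$ is reduced. In our charts, its unit ball in $W\otimes\RR^2$ has volume $e^{o(T)}V$, where
\[
\log(1/V)=6t\dim pW+2(1+\eps)t\dim(R\cap W).
\]
Let $h_z$ be an inner product whose norm is within a dimensional constant of $\|\cdot\|_*$ at $z$.

Consider a time in $[t_1,-t]$. All surfaces then have the same, exponentially small, value of $\rho$. Partition the region $\sys\ge e^{-\sqrt T}$ into pieces that lie well inside charts of moderate size, and lift these pieces to the covering space. Cut each piece into unit cubes for $e^rh_z$, where $z$ is one of its points. Together with a single atom for the region $\sys<e^{-\sqrt T}$, this defines a partition $\cP_r$.

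\begin{proposition}\label{prop:entropy}
For large $T$, there is a probability measure $\sigma$ within $o(1)$ of $\mu^+_{-t}$ in total variation, which meets $e^{O(T)}$ atoms of $\cP_0$ and satisfies
\[
\sH(\sigma,\cP_0)\ge\log(1/V)-C\eps t.
\]
\end{proposition}

\begin{proof}
Condition $\mu_{t_1}^+$ on lying in our charts. The result satisfies the entropy bound by Proposition \ref{prop:spread}. Run the walk from this measure until time $-t$. At time $n$ we get a measure $\sigma_n\le(1+o(1))\mu_n^+$. It meets $e^{O(T)}$ atoms, because the transport matrices are integral and have norm $e^{O(T)}$. We must show that it loses only $o(T)$ entropy.

Let $\bar\sH$ be the entropy for $\cP_r$, averaged over $r\in[0,\sqrt T]$. It differs from the entropy for $\cP_0$ by $O(\sqrt T)$. Fix a large integer $\tau$. Let $\mathcal C$ be the partition of the pieces into coordinate cubes of side $e^{-T^{2/3}}$. For a cube $Q\in\mathcal C$, let $\Psi_Q$ be the function of Lemma \ref{lem:convex} for the conditional measure of $\sigma_n$ on $Q$, with $L=\sqrt T$. For $g=1$ and for $g=g_\tau u_s$,
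\begin{equation}\label{eq:local}
\bar\sH(g_*\sigma_n)=\sH(\sigma_n,\mathcal C)+\int\Psi_{\mathcal C(z)}(g^*h_{gz})\,d\sigma_n(z)+O(1),
\end{equation}
with an error independent of $\tau$ once $T$ is large.

To see this, note that by \eqref{eq:tight} the thin atom is negligible, and the pieces of $\cY$ containing $z$ and $gz$ carry bounded entropy. Given these pieces, $g$ is linear on each $Q$, and the preimage of an atom of $\cP_r$ meets boundedly many cubes $Q$. On each cube, the relevant norms agree up to moderate factors, whose logarithms have bounded mean. This proves \eqref{eq:local}.

By concavity of entropy, $\bar\sH(\sigma_{n+\tau})-\bar\sH(\sigma_n)$ is at least $-O(1)$ plus the mean over $z$ of
\begin{equation}\label{eq:increment}
\int\Psi\big((g_\tau u_s)^*h_{g_\tau u_sz}\big)\chi_\tau(s)\,ds-\Psi(h_z),\qquad\Psi=\Psi_{\mathcal C(z)}.
\end{equation}
This is always at least $-C\tau$. Typically $z$ is exponentially close to $\cL$, and we may replace it by a point of $\cL$, changing norms by moderate factors.

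Choose an orthogonal complement to $Z$ at that point, and extend it flatly. Rescale the complement by $e^{3t}$ and $Z$ by $e^{(1+\eps)t}$. As $T\to\infty$ with $\tau$ fixed, $\|\cdot\|_*$ becomes the maximum of the quotient norm on $H/Z$ and the restricted norm on $Z$. Compare this with the sum of the Hodge product on $H/Z\cong F^\perp$ and a constant product on $Z$, tensored with the product on $\RR^2$. Lemmas \ref{lem:jensen} and \ref{lem:convex} apply to the latter family. So, up to terms of bounded mean, \eqref{eq:increment} is at least
\[
-C\,\EE\log\max\big(\|B|_Z\|,\|B^{-1}|_Z\|\big),
\]
where $B$ is the transport over $\tau$ steps.

The averages of $\mu_n$ over our progression of times converge to $\nu$. Indeed, their limits are $U$-invariant, and are absolutely continuous with respect to $\nu$ by Proposition \ref{prop:limit}. The exponents of $Z$ vanish, so the average loss per step is $o(\tau)$ as first $T$ and then $\tau$ tends to infinity. The total loss is therefore $o(T)$.
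\end{proof}

\section{Extra invariance}\label{sec:invariance}

\begin{theorem}\label{thm:invariance}
If $\mu$ is reduced, then its conditional measures on the leaves $z+(W\cap y^\perp)$ are Lebesgue.
\end{theorem}

Work in any chart at time $0$. Let $f$ be a smooth compactly supported function, and let $w(y)\in W\cap y^\perp$ depend smoothly on $y$. It suffices to show that $\int\partial_{(w,0)}f\,d\mu_0^+=0$. Put
\[
w^\circ=w-\frac{\langle x,w\rangle}{\langle x,y\rangle}\,y\ \in\ W\cap x^\perp\cap y^\perp,\qquad\psi=\partial_{(w^\circ,0)}f.
\]
The coefficient of $y$ is constant along $U$. So the field $(w^\circ,0)$ is divergence free, and by $U$-invariance it is enough to show that $\int\psi\,d\mu_0^+=0$.

Write $\psi_s=\psi\circ g_tu_s$, $f_s=f\circ g_tu_s$, and $\mathsf A\psi=\int\psi_s\chi_t(s)\,ds$. A {\bf flat box} is the part of an affine space $(v+W)\times W$ that lies in one of our charts, where $\rho(v)$ has its value at time $-t$.

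\begin{lemma}\label{lem:L2}
On every flat box, $\int|\mathsf A\psi|^2\le e^{-\kappa t/2+o(T)}$ for Lebesgue measure.
\end{lemma}

\begin{proof}
Let $\eta$ be a smooth cutoff on a slightly larger box. Let $a=e^{-t}w^\circ\circ g_tu_s$, transported back to the box, so that $\psi_s=\partial_{(a,0)}f_s$. For $s'\ne s$,
\[
(s-s')(a,0)=\zeta'-\zeta,\qquad\zeta=(-sa,a),\quad\zeta'=(-s'a,a).
\]
The map $g_tu_s$ takes $\zeta$ to $(0,e^{-2t}w^\circ)$, so $\partial_\zeta f_s=O(e^{-2t})$. It takes $\zeta'$ to $((s-s')w^\circ,e^{-2t}w^\circ)$, so $\operatorname{div}\zeta'=O(e^{-2t})$. The map $g_tu_{s'}$ takes $\zeta'$ to $(0,e^{-t}a)$, so $\partial_{\zeta'}\psi_{s'}=O(\|a\|)$ by \eqref{eq:trivial}. Integrating the term $\partial_{\zeta'}f_s$ by parts gives
\[
\left|\int\eta\,\psi_s\psi_{s'}\right|\le\frac{e^{o(T)}}{|s-s'|}\int_{\operatorname{supp}(\eta f_s)}\big(\|a\|+e^{-2t}\big).
\]
We always have $\|a\|\le C$. By Lemma \ref{lem:hyp}, the $\chi_t$-average of $\|a\|$ over $s$ is at most $e^{-\kappa t+o(T)}$ at every point of the box. Use the displayed bound when $|s-s'|\ge e^{-\kappa t/2}$, and the trivial bound otherwise.
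\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invariance}]
We have $\int\psi\,d\mu_0^+=\int\mathsf A\psi\,d\mu^+_{-t}$. By Lemma \ref{lem:sections}, transport over $[-t,0]$ typically has norm $e^{o(T)}$ on $Z$ and on $\hW/W$, in both directions. This has two consequences for a typical point $z$ at time $-t$.

First, consider a displacement of $*$-norm $e^{o(T)}$. It is the sum of a vector of norm $e^{-3t+o(T)}$ and a vector of $Z\otimes\RR^2$ of norm $e^{-(1+\eps)t+o(T)}$. For all but a proportion $o(1)$ of the parameters $s$, its image under $g_tu_s$ has norm at most $e^{-\eps t+o(T)}$. So $\mathsf A\psi$ varies by $o(1)$ under such displacements.

Second, since $\mu$ is reduced, $x\bmod W$ lies in a fixed coset of $(W+Z)/W$ and has norm at most $e^{-t+o(T)}$. So there are $e^{C\eps t}$ flat boxes such that $z$ is within $*$-distance $1$ of one of them.

The typical points therefore meet at most $e^{C\eps t}/V$ atoms of $\cP_0$. Near each typical point with $|\mathsf A\psi|\ge\eps$, there is a unit $*$-ball in one of the boxes on which $|\mathsf A\psi|\ge\eps/2$. By Lemma \ref{lem:L2}, these points meet at most $e^{(C\eps-\kappa/2)t}/V$ atoms. If they have mass $b$, then
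\[
\sH(\sigma,\cP_0)\le\log(1/V)+C\eps t-b\kappa t/2+o(T).
\]
Proposition \ref{prop:entropy} gives $b\le C\eps$. Thus $|\int\psi\,d\mu_0^+|\le C\eps$, and $\eps$ was arbitrary.
\end{proof}

\part{Identifying the measure}\label{part:3}

\section{Reduced measures}\label{sec:reduced}

To a leaf $z+(W\cap y^\perp)$, associate the strong unstable leaf of $\bar z$ in $\cL^1$, together with the flat vector $v=x\bmod W$. This is a leaf in the total space of $\hH/W$ over $\cL^1$, and it determines the original leaf. Both are affine spaces over $W\cap y^\perp$, with the volume induced by that of $W$ and by $\langle\cdot,y\rangle$. So a measure on either space that has these volumes as conditionals has a {\bf transfer} to the other, defined by keeping the same transverse measure.

We use this in two cases. One is a reduced measure $\mu$. The other is the locally defined product of $\nu$ and Haar measure on a compact orbit closure $\Omega$. The transfer of the latter has the local form \eqref{eq:sheet} and is $U$-invariant. After normalization it is, by definition, $\nu_{\cL,\Omega}$.

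\begin{lemma}\label{lem:transfer}
In both cases the transfer is finite.
\end{lemma}

\begin{proof}
There is a finite union of charts of $\cL^1$ near which almost every backward orbit spends more than half of its time. Along these orbits the displacement $v$ tends to zero. In each chart, choose a linear lift $a_y(v)\in y^\perp$ of $v$ that depends only on $y$. For small $v$, the map $(\bar z,v)\mapsto\bar z+a_y(v)$ is injective and is a translation on each leaf. So it locally identifies the images under $g_{-t}$ of the measure and of its transfer.

The image of the transfer therefore has bounded mass in this region, uniformly in $t$. Average over $t$ and apply Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $\cV$ be a tensor power of $\hW/W$. A measurable section of $\cV$ over $(\cL^1,\nu)$ that is flat along strong unstable leaves is flat.
\end{lemma}

\begin{proof}
Linear relations among the values of such sections are $U$-invariant, hence constant. So these sections form a finite-dimensional space $\mathcal S$. The flow $g_t$ acts on it by a one-parameter group $e^{tA}$. Since the exponents of $\cV$ vanish, recurrence shows that $A$ has purely imaginary spectrum.

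Choose a flat filtration $\cV^j$ whose quotients have flat norms. Suppose that the sections are flat along stable leaves modulo $\cV^j$. For typical $z,z'$ on one stable leaf, taking the difference of values defines a linear map $D:\mathcal S\to\cV^j/\cV^{j-1}$. The corresponding map for $g_tz,g_tz'$ is $De^{tA}$. By Lusin's theorem and the ergodic theorem, this tends to zero along a sequence $t\to\infty$. As the spectrum of $A$ is imaginary, $D=0$.

By induction, the sections are flat along stable leaves. They are then invariant under both horocycle flows, hence under $g_t$, and so they are locally constant.
\end{proof}

A probability measure $\vartheta$ on a vector space determines a positive semidefinite symmetric tensor $Q(\vartheta)$, which is definite on the span of the support. It can be chosen equivariantly under linear maps, as follows. On the dual of the span, put $c=\inf_{\ell\ne0}\vartheta(\ell\ne0)>0$. Take the John ellipsoid of the convex hull of the bounded set $\{\ell:\int\min(1,|\ell|)\,d\vartheta\le c/2\}$.

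\begin{proposition}\label{prop:reduced}
A reduced measure is twisted affine.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:invariance}, Lemma \ref{lem:transfer} and (F6), the transfer of $\mu$ projects to a multiple of $\nu$. Its conditional probability measures $\vartheta$ on the fibers of $\hW/W$ are flat along strong unstable leaves. By Lemma \ref{lem:flat}, $Q(\vartheta)$ is flat. So $v$ lies in a flat subbundle with a flat norm, and its norm is constant by ergodicity.

Applying Lemma \ref{lem:flat} to the moments of $\vartheta$ shows that $\vartheta$ is flat, and so invariant under monodromy. By ergodicity, it is the Haar measure on a single compact orbit closure.
\end{proof}

\section{Proof of the classification}

It remains to rule out invariant sections of bundles with a positive exponent. We first do this over $\cL$ itself.

\begin{lemma}\label{lem:noform}
Let $\cV\subset\Ha$ be a flat subbundle over a finite cover of $\cL$, with top exponent $0<\lambda<1$ and top Oseledets space $E$. There is no nonzero positive semidefinite $U$-invariant measurable section of $\Sym^2E$ over $\nu$.
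\end{lemma}

\begin{proof}
Such sections form a closed pointed cone in a finite-dimensional space, and $g_t$ preserves this cone. If it is nonzero, it contains an invariant ray. By recurrence, a section $Q$ on this ray satisfies $Q(g_tz)=e^{-2\lambda t}Q(z)$. The center of $G$ acts through a finite group, and we sum $Q$ over it. Then $Q(gz)$ is an even function of the bottom row $\mathbf r$ of $g$, homogeneous of degree $2\lambda$.

The intersection form induces a symmetric pairing $b$ on $\Sym^2\cV$. Pair $Q(z)$ with the value of $Q$ at the rotation of $z$ by $\pi/2$. The result is $g_t$-invariant, so it is a constant $c$. On almost every orbit, for almost all $\mathbf r$ and $\mathbf r'$,
\[
b\big(Q(\mathbf r),Q(\mathbf r')\big)=c\,|\det(\mathbf r,\mathbf r')|^{2\lambda}.
\]
The left side is a kernel of finite rank. The functions $s\mapsto|s-s'|^{2\lambda}$ are linearly independent, since they are singular at different points. So $c=0$.

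The supports of $Q$ along an orbit therefore span an isotropic $G$-invariant subbundle. It has the exponent $\lambda>0$, contradicting (F5).
\end{proof}

\begin{proposition}\label{prop:allreduced}
The measure $\mu$ is reduced.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:reduce} and Proposition \ref{prop:reduced}, the law $m$ of $z^\flat$ is twisted affine. Suppose that $v'=x\bmod\hW$ is nonzero. Pass to a finite cover of $\cL$ on which the Zariski closure of the monodromy is connected, and lift the measures.

By (F3) and (F4), the bundle $W^\perp/Z$ is a sum of strongly irreducible flat subbundles of $\Ha$. Project $v'$ to one of them, $\cV$, in which it is not almost surely zero. The top exponent of $\cV$ lies in $(0,1)$. By Lemma \ref{lem:sections}(1), the projection lies in the top Oseledets space $E$, which is unchanged by translation. Its conditional law given $z^\flat$ determines a nonzero positive semidefinite $U$-invariant section $Q$ of $\Sym^2E$ over $m$.

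We show that $Q$ is constant along the leaves of $m$. Granting this, transfer $Q$, and average the centered Gaussian measures with covariance $Q$ over $\Omega$. The tensor associated to this average is a section over $\nu$, contradicting Lemma \ref{lem:noform}.

From here on, $z$ has law $m$. Let $B$ be the transport on $\cV$ from $g_{-t}z$ to $z$. We claim that, along some sequence $t\to\infty$,
\begin{equation}\label{eq:conformal}
\|B\|\cdot\|(B|_E)^{-1}\|\quad\text{is bounded in probability.}
\end{equation}
For $\nu$, (F5) and the Cartan decomposition of the random walk give a sequence along which the first $\dim E$ singular values have ratios bounded in probability. Transversality of the Oseledets spaces then gives \eqref{eq:conformal} for $\nu$. It passes to $m$, because $z$ is a translate of a point $\bar z$ that can be chosen with absolutely continuous law.

In a chart, let $w$ be a small multiple of one of the fields $w^\circ$ of \S\ref{sec:invariance}. Put $s=e^{2t}$ and $z'=z+(w,-w/s)$. This point lies on the same manifold \eqref{eq:sheet} as $z$, and its law is at most $Cm$. We have
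\[
z'\to z+w,\qquad u_sz'=u_sz+(0,-w/s),\qquad g_{-t}z'=g_{-t}z+e^{-t}(w,-w).
\]
By \eqref{eq:hyp} and \eqref{eq:trivial}, the last two displacements tend to zero in probability. Lusin's theorem now gives three convergences in probability:
\begin{itemize}
\item $Q(z')\to Q(z+w)$ in the norm at $z$;
\item $Q(z')-Q(z)\to0$ in the norm at $u_sz$, by $U$-invariance;
\item the angle between $E(z')$ and $E(z)$ tends to zero at $g_{-t}z$.
\end{itemize}
For the third, we use that the law of $y$ under $(g_{-t})_*m$ has bounded density in each fixed chart, as in Lemma \ref{lem:transfer}.

Let $Q'$ be the image of $Q(z')$ under the orthogonal projection to $E(z)$ at $g_{-t}z$. Since $g_{-t}u_sz=u_1g_{-t}z$, the bound \eqref{eq:conformal} applies to the transports from $g_{-t}z$ to both $z$ and $u_sz$. So $Q'-Q(z')\to0$ in both norms. The same bound shows that these two norms are proportional on $E(z)$, up to a factor bounded in probability.

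Now $Q'-Q(z)$ lies in $\Sym^2E(z)$, and where $Q(z)\ne0$ it is small relative to $Q(z)$ at $u_sz$. It is therefore small relative to $Q(z)$ at $z$. Hence $Q(z+w)=Q(z)$ wherever $Q(z)\ne0$, and so almost everywhere, on replacing $w$ by $-w$. These translations and $U$ generate all translations of the leaf.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Propositions \ref{prop:reduced} and \ref{prop:allreduced} show that $\mu$ is twisted affine.

Conversely, $\nu_{\cL,\Omega}$ is $U$-invariant, and it is finite by Lemma \ref{lem:transfer}. Its typical backward orbit is asymptotic to a generic orbit in $\cL$, so its typical surface has no interior horizontal saddle connection. Its ergodic components are therefore twisted affine. They have the same $\cL$ and $\Omega$, so the measure is ergodic.

Finally, suppose that $|f|=1$ and $f(u_sz)=e^{i\vartheta s}f(z)$. In a chart, choose $x_0\in W$ smoothly with $\langle x_0,y\rangle=1$. For fixed $c\in\RR$, put
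\[
z'=\big(x+cx_0/s,\ y/(1+c/s)\big).
\]
This lies on the same manifold \eqref{eq:sheet} as $z$, and tends to $z$ as $s\to\infty$. Write $x_0=(x+sy)-sy+(x_0-x)$. The last term lies in $y^\perp$, so its norm at $u_sz$ is $o(s)$ in probability, by \eqref{eq:hyp} and \eqref{eq:trivial}. Hence the distance between $u_sz'$ and $u_{s-2c}z$ tends to zero in probability.

Lusin's theorem gives $e^{2ic\vartheta}=1$ for every $c$, so $\vartheta=0$. Thus the measure is weakly mixing.
\end{proof}

\end{document}
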